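\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Xmin}{X_{\min}}

\title{Marked points and thin groups of affine automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

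\begin{document}

\begin{abstract}
Let $\Gamma$ be any non-elementary group of affine automorphisms of a translation surface that does not cover a torus. We prove that $\Gamma$ has finitely many finite orbits, and that these orbits and branched coverings account for every constraint on the orbit of a tuple of marked points. The corresponding statement holds for stationary measures. For one point, random walks equidistribute exponentially fast, with no Diophantine condition on the starting point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The affine automorphisms of a translation surface move marked points around the surface. This paper describes that motion for every non-elementary group of automorphisms, however small, beginning with the case of one point.

\head{Periodic points.} Let $X=(X,\omega)$ be a translation surface and let $\Aff(X)$ be its group of orientation preserving affine automorphisms. Taking derivatives maps $\Aff(X)$, with finite kernel, onto a discrete subgroup of $SL(2,\bR)$. A subgroup $\Gamma\subset\Aff(X)$ is \emph{non-elementary} if it is not virtually cyclic. Write $\Per(\Gamma)$ for the set of points of $X$ with finite $\Gamma$-orbit. It contains the zeros of $\omega$.

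\begin{thm}\label{T:per}
Suppose $X$ is not a branched cover of a torus, and let $\Gamma\subset\Aff(X)$ be non-elementary. Then $\Per(\Gamma)$ is finite, and every other point of $X$ has dense orbit.
\end{thm}

The hypothesis on $X$ is necessary: a torus cover with such a group is square-tiled, and $\Per(\Gamma)$ is then dense. We keep the hypotheses of Theorem \ref{T:per} for the rest of the paper. The group $\Gamma$ need not be a lattice or contain a parabolic element. For instance, it could be generated by high powers of two pseudo-Anosov maps with different axes. It could also be the full affine group of the Arnoux--Yoccoz surface, which is non-elementary and has no parabolics \cite{HL,HLM}.

\head{Point markings.} By a theorem of M\"oller \cite[Theorem 2.6]{Mo}, there is a translation covering $X\to\Xmin$ that factors through every translation covering with domain $X$. The surface $\Xmin$ has at most one involution $J$ negating its one-form. Following Apisa and Wright \cite[Lemma 3.3]{AW}, let $\pi_Q$ be the map from $X$ to $\Xmin/J$, or to $\Xmin$ if there is no such involution. Define
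\[
E_n=\{y\in X^n:\ y_i\in\Per(\Gamma)\text{ for some }i,\text{ or }\pi_Q(y_i)=\pi_Q(y_j)\text{ for some }i\ne j\}.
\]
This set is closed and invariant under the diagonal action of $\Gamma$.

Call a probability measure $\mu$ on $\Aff(X)$ \emph{admissible} if its support is finite, contains the identity, and generates a non-elementary group. Whenever $\mu$ appears, $\Gamma$ is this group. A measure $\nu$ is \emph{stationary} if $\mu*\nu=\nu$. Let $m$ denote normalized Lebesgue measure on $X^n$.

\begin{thm}\label{T:main}
For every non-elementary $\Gamma$ and every $n$, each point of $X^n\setminus E_n$ has dense orbit in $X^n$. If $\mu$ is admissible, then $m$ is the only stationary probability measure on $X^n\setminus E_n$, and for each $p\notin E_n$,
\[
\frac1N\sum_{k=1}^N\mu^{*k}*\delta_p\longrightarrow m .
\]
\end{thm}

When $X=\Xmin$ this determines all orbit closures. Indeed, every tuple has a subtuple outside the exceptional set such that each remaining coordinate is periodic, or is equal to $y_j$ or $Jy_j$ for some $y_j$ in the subtuple. So orbit closures depend on $\Gamma$ only through its action on the finite set $\Per(\Gamma)$.

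\head{Rates.} For one point we have a much stronger statement. Let $d$ be the flat distance, and let $\|f\|$ be the sum of the supremum of $|f|$ and the Lipschitz constant of $f$.

\begin{thm}\label{T:rate}
Let $\mu$ be admissible. There are $c,C>0$ such that for all $y\in X\setminus\Per(\Gamma)$, all $k\ge0$ and all Lipschitz $f$,
\[
\left|\int f(gy)\,d\mu^{*k}(g)-\int f\,dm\right|\le \frac{C\,\|f\|\,e^{-ck}}{d(y,\Per(\Gamma))}.
\]
\end{thm}

On a torus the rate depends on how well $y$ is approximated by rational points \cite{BFLM}. No such condition appears here, even though many non-periodic points can have very large stabilizers. The reason is that the infinite orbits are uniformly non-amenable. Let $Pf(y)=\sum_g\mu(g)f(gy)$.

\begin{thm}\label{T:gap}
Let $\mu$ be admissible. Then $P$ has norm less than $1$ on the space $\ell^2(X\setminus\Per(\Gamma))$ of functions that are square-summable for counting measure.
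\end{thm}

\head{Context.} Apisa and Wright \cite{AW} showed that $GL^+(2,\bR)$ equivariant point markings come from periodic points and covering constructions, using the theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}. Over a closed orbit, their theorem describes the closed invariant sets of a lattice acting on $X^n$. These sets had been shown to be linear by Eskin, Marklof and Witte Morris \cite{EMWM}. The finiteness of $\Per(\Gamma)$ is due to Gutkin, Hubert and Schmidt \cite{GHS} when $\Gamma$ contains two transverse parabolics. M\"oller \cite{Mo} gave another proof for lattices, and Eskin, Filip and Wright \cite{EFW} proved the analogue for all orbit closures. Those arguments use cylinder twists or the $SL(2,\bR)$ action. Neither is available for a general non-elementary group, and we use neither.

The homogeneous models for our results are the theorems of Guivarc'h--Starkov \cite{GS}, Muchnik \cite{Mu}, Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} and Benoist--Quint \cite{BQ1}. For $n=1$, the statement about stationary measures is close to the theorem of Brown and Rodriguez Hertz \cite{BRH} on smooth actions. Cantat and Dujardin \cite{CD} prove finiteness of finite orbits for groups of automorphisms of projective surfaces that contain parabolics. For lattices, Theorem \ref{T:gap} is closely related to the bounds on critical exponents of Lehnert \cite{Le} and Solan \cite{So}. Shrinking target problems for affine groups are studied in \cite{JS}.

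Several ideas are borrowed. Raising dimension with Bourgain's projection theorem and concluding with a spectral gap is the scheme of B\'enard and He \cite{BH}, which descends from \cite{BFLM}. Lemma \ref{L:repel} is a Margulis inequality as in \cite{EMa}, and Proposition \ref{P:L2} adapts Burger's argument for the torus \cite{Bu}. Deriving a contradiction from a limiting invariant section is the strategy of \cite{EFW} and \cite{So}. The bounded solution in Proposition \ref{P:section} is the construction of Franks and Fathi \cite{Fa}.

Our results do not contain those of \cite{AW}, since they say nothing when $\Aff(X)$ is elementary. The constants are not explicit, and we have not obtained a rate for more than one point.

\begin{prob}
Prove Theorem \ref{T:rate} on $X^n$, with $E_n$ in place of $\Per(\Gamma)$.
\end{prob}

\head{Organization.} Section \ref{S:back} collects background. Section \ref{S:dim} shows that measures of positive dimension equidistribute. Section \ref{S:one} proves Theorems \ref{T:per}, \ref{T:rate} and \ref{T:gap}, and Section \ref{S:many} proves Theorem \ref{T:main}.

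\section{Background}\label{S:back}

\subsection{Conventions.}
Fix an admissible $\mu$. Groups that are not finitely generated are treated at the ends of Sections \ref{S:one} and \ref{S:many}. Let $\Sigma$ be the set of zeros of $\omega$. For $g\in\Gamma$ and $v\in\bR^2$, we write $gv$ for the image of $v$ under the derivative of $g$, and $\|g\|$ for the norm of the derivative. Let $g_k=h_k\cdots h_1$, where the $h_i$ are independent with law $\mu$. Let $L\geq2$ bound $\|h\|$ for $h\in\supp\mu$. The notation $A\lesssim B$ means $A\le CB$ for a constant $C$.

The group $\Gamma$ contains hyperbolic elements. They are pseudo-Anosov, and hence mixing for $m$. It has no finite orbit on $\bP^1(\bR)$, and therefore no invariant probability measure there. Since $\supp\mu$ contains the identity, the operator $P$ has norm $1$ in a unitary representation only if there are unit vectors $\xi_j$ with $\|g\xi_j-\xi_j\|\to0$ for all $g\in\Gamma$. We call such vectors \emph{almost invariant}.

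\subsection{Products of random matrices.}
Let $\theta(g)\in\bP^1(\bR)$ be the direction most contracted by $g$. The following facts are due to Furstenberg, Le Page and Guivarc'h; see \cite[Chapters 13 and 14]{BQ2} or \cite[Section 4]{BFLM}.

\begin{thm}\label{T:rmp}
There are $\lambda,\kappa>0$ with the following properties.
\begin{enumerate}
\item For each $\eta>0$ there is $c>0$ such that, uniformly over unit vectors $v$,
\[
\Prob\big(\,\big|\log|g_kv|-\lambda k\big|>\eta k\big)\lesssim e^{-ck}.
\]
The same holds with $\|g_k\|$ in place of $|g_kv|$.
\item For every interval $I\subset\bP^1(\bR)$, $\Prob(\theta(g_k)\in I)\lesssim|I|^\kappa+e^{-\kappa k}$.
\end{enumerate}
\end{thm}

Given a finite set of automorphisms, there is $r_0>0$ with the following property.

\smallskip
\noindent$(*)$ \emph{If $d(y,y')\le r_0$, then the shortest path from $y$ to $y'$ consists of at most two segments, and each of the given automorphisms takes it to the shortest path between the images of $y$ and $y'$.}
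\smallskip

\noindent Indeed, affine maps preserve the condition that an angle at a zero is at least $\pi$, so they preserve local geodesics. Short local geodesics are minimizing because all cone angles are at least $2\pi$.

\begin{lem}\label{L:repel}
There are $s,c>0$ such that for all $y\ne y'$ and $k\geq 0$,
\[
\bE\,d(g_ky,g_ky')^{-s}\lesssim e^{-ck}d(y,y')^{-s}+1 .
\]
If $F$ is a finite invariant set, then likewise $\bE\,d(g_ky,F)^{-s}\lesssim e^{-ck}d(y,F)^{-s}+1$.
\end{lem}

\begin{proof}
By Theorem \ref{T:rmp}(1) and the bound $|g_kv|\ge L^{-k}|v|$, there are $s\in(0,1]$ and $k_0$ such that $\bE|g_{k_0}v|^{-s}\le\frac14|v|^{-s}$ for all $v\neq 0$. Apply $(*)$ to the support of $\mu^{*k_0}$, and let $v$ be the longer of the two segments. This gives
\[
\bE\,d(g_{k_0}y,g_{k_0}y')^{-s}\le\tfrac12d(y,y')^{-s}+C,
\]
where the constant accounts for pairs at distance more than $r_0$. Iterating proves the first claim. Summing over $y'\in F$ proves the second.
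\end{proof}

\subsection{Almost invariant measures.}

\begin{lem}\label{L:blowup}
Let $F\subset X$ be a finite invariant set. Let $\rho_j$ be probability measures on $X\setminus F$ such that $g\rho_j-\rho_j\to0$ in total variation for every $g\in\Gamma$. Then every weak limit of the $\rho_j$ gives no mass to $F$.
\end{lem}

\begin{proof}
For $y$ near $F$, let $u(y)\in\bP^1(\bR)$ be the direction of the short segment from $F$ to $y$. Extend $u$ measurably to $X\setminus F$. For each $g$ we have $u(gy)=gu(y)$ in a neighborhood of $F$. Push $\rho_j$ forward to $X\times\bP^1(\bR)$ by $y\mapsto(y,u(y))$ and pass to a limit. The restriction of the limit to $F\times\bP^1(\bR)$ is invariant. Its projection to $\bP^1(\bR)$ is then invariant, so it is zero.
\end{proof}

\begin{prop}\label{P:L2}
The operator $P$ has norm less than $1$ on the space of functions in $L^2(X^n,m)$ with integral zero.
\end{prop}

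\begin{proof}
Suppose $\xi_j$ are almost invariant unit vectors in this space. The diagonal action is ergodic, because $\Gamma$ contains a mixing element, so $\xi_j\to0$ weakly. After passing to a subsequence, $|\xi_j|^2m$ converges to a probability measure $\rho$. Applying Lemma \ref{L:blowup} to each marginal shows that $U=(X\setminus\Sigma)^n$ has full $\rho$-measure.

A further subsequence has a microlocal defect measure \cite{Ge}. This is the measure on the cosphere bundle of $U$ whose integral against the symbol of a compactly supported pseudodifferential operator $A$ of order zero is $\lim\langle A\xi_j,\xi_j\rangle$. It projects to $\rho$, so it has mass one. It is natural under volume preserving diffeomorphisms, so it is $\Gamma$-invariant. A covector on $U$ has $n$ components, each a linear form on $\bR^2$. Sending it to the kernel of its first non-zero component is an equivariant Borel map to $\bP^1(\bR)$. We obtain an invariant probability measure on $\bP^1(\bR)$, which is impossible.
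\end{proof}

\subsection{The trace field.}\label{SS:field}
Kenyon and Smillie \cite[Appendix]{KS} showed that the trace of each hyperbolic element of $\Aff(X)$ generates the same number field $K\subset\bR$, and that the rational span of the absolute periods is a two dimensional vector space over $K$. After a linear change of coordinates, this span is $K^2$, and derivatives of automorphisms lie in $SL(2,K)$. Since $X$ does not cover a torus, $K\ne\bQ$.

Let $\Lambda$ be the finitely generated group of holonomies of paths with endpoints in $\Sigma$. If $\gamma$ is hyperbolic and fixes $\Sigma$ pointwise, then $(\gamma-I)\Lambda$ consists of absolute periods. Hence $\Lambda\subset K^2$.

Triangulate $X$ with vertex set $\Sigma$ and choose a vertex of each triangle. Let $z(y)\in\bR^2$ be the holonomy of the segment to $y$ from the chosen vertex of a triangle containing $y$. Then
\begin{equation}\label{E:cocycle}
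z(gy)=gz(y)+c(g,y),\qquad c(g,y)\in\Lambda .
\end{equation}
For fixed $g$, the function $c(g,\cdot)$ takes finitely many values and is locally constant off a finite union of segments. The set
\[
Z=\{y\in X: z(y)\in K^2\}
\]
is countable and invariant. By \eqref{E:cocycle}, it contains every point fixed by a hyperbolic element. In particular it contains $\Per(\Gamma)$.

Fix an embedding $\sigma:K\to\bC$ other than the inclusion. Write $g^\sigma$ for the image under $\sigma$ of the derivative of $g$.

\begin{lem}\label{L:conj}
There is a hyperbolic $\gamma\in\Gamma$ such that $\gamma^\sigma$ has an eigenvalue of modulus greater than $1$. The group $\Gamma^\sigma$ has no finite orbit and no invariant probability measure on $\bP^1(\bC)$.
\end{lem}

\begin{proof}
The group $\Gamma^\sigma$ contains a non-abelian free group. So it is not virtually solvable, and has no finite orbit on $\bP^1(\bC)$. Suppose all its traces lie in $[-2,2]$. Traces generate $K$, so $\Gamma^\sigma$ is a subgroup of $SL(2,\bR)$ with no hyperbolic element. Such a group is solvable, a contradiction. Hence some $\gamma^\sigma$ has an eigenvalue of modulus greater than $1$. The element $\gamma$ is neither parabolic nor of finite order, so it is hyperbolic by discreteness. Finally, an invariant measure would be supported on the two fixed points of $\gamma^\sigma$, and its support would be a finite invariant set.
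\end{proof}

\section{From positive dimension to equidistribution}\label{S:dim}

Write points of $X^n$ as $(x,y)$ with $x\in X^{n-1}$ and $y\in X$. In this section $\cN$ is a set of probability measures on $X^n$, each projecting to $m$ on $X^{n-1}$, such that $\mu*\cN\subset\cN$. The disintegration of a measure $\nu$ over $m$ is written $\nu_x$. When $n=1$ the variable $x$ is absent.

\begin{defn}
A measure $\nu$ is \emph{$(\alpha,r,c)$-spread} if there is a measure $\nu'\le\nu$ such that $\nu-\nu'$ has mass at most $r^c$, and $\nu'_x(B)\le r^\alpha$ for almost every $x$ and every ball $B\subset X$ of radius $r$.

The family $\cN$ has \emph{dimension at least $\alpha$} if there are $c,C>0$ such that $\mu^{*k}*\nu$ is $(\alpha,r,c)$-spread for all sufficiently small $r$, all $k\ge C\log(1/r)$ and all $\nu\in\cN$.
\end{defn}

\begin{prop}\label{P:boot}
If $\cN$ has dimension at least $\alpha$ for some $\alpha>0$, then there is $c>0$ such that for all $\nu\in\cN$ and all Lipschitz $f$,
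\[
\left|\int f\,d(\mu^{*k}*\nu)-\int f\,dm\right|\lesssim e^{-ck}\|f\| .
\]
\end{prop}

We need Bourgain's projection theorem \cite{Bo}, in the form stated by He \cite[Theorem 1]{He}. Let $N_\delta$ denote covering number at scale $\delta$.

\begin{thm}[Bourgain]\label{T:proj}
Given $0<\alpha<2$ and $\kappa>0$, there is $\e_0>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit disc with $N_\delta(A)\ge\delta^{-\alpha+\e_0}$, and let $\pi$ be a probability measure on $\bP^1(\bR)$. Suppose that
\[
N_\delta(A\cap B)\le\delta^{-\e_0}\rho^\kappa N_\delta(A)\quad\text{and}\quad\pi(I)\le\delta^{-\e_0}\rho^\kappa
\]
for all balls $B$ and intervals $I$ of radius $\rho\ge\delta$. Then for $\theta$ outside a set of $\pi$-measure $\delta^{\e_0}$, every $A'\subset A$ with $N_\delta(A')\ge\delta^{\e_0}N_\delta(A)$ has a projection along $\theta$ with covering number at least $\delta^{-\alpha/2-\e_0}$.
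\end{thm}

\begin{lem}\label{L:strips}
Given $0<\alpha<2$ and $\kappa>0$, there is $\e>0$ such that the following holds for small $\delta$. Let $\nu$ be a measure of mass at most $1$ on the unit disc, and let $\pi$ be a probability measure on $\bP^1(\bR)$. Suppose $\nu(B)\le\delta^{-\e}\rho^\alpha$ and $\pi(I)\le\delta^{-\e}\rho^\kappa$ for all balls and intervals of radius $\rho\geq\delta$. Then for $\theta$ outside a set of $\pi$-measure $\delta^\e$, one can remove mass at most $\delta^\e$ from $\nu$ so that every strip of width $\delta$ in direction $\theta$ has mass at most $\delta^{\alpha/2+\e}$.
\end{lem}

\begin{proof}
We may assume $\kappa\le\alpha$. Put $\e=\e_0/10$. Cut the plane into squares of side $\delta$ and discard those of mass less than $\delta^3$. Sort the others into $O(\log(1/\delta))$ classes, so that masses within a class agree up to a factor of $2$. Discard the classes of total mass less than $\delta^{2\e}$.

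Let $A$ be the set of centers of the squares in a remaining class. Then $|A|\gtrsim\delta^{-\alpha+3\e}$ and $|A\cap B|\lesssim\delta^{-3\e}\rho^\alpha|A|$, so Theorem \ref{T:proj} applies. Take $\theta$ outside the exceptional sets of all the classes.

Cut the plane into strips of width $\delta$ in direction $\theta$. Call a strip heavy if the squares centered in it have total mass more than $\delta^{\alpha/2+2\e}$. There are at most $\delta^{-\alpha/2-2\e}$ heavy strips. By Theorem \ref{T:proj}, they contain a proportion $O(\delta^{\e_0})$ of each $A$. Discard the squares centered in heavy strips. Every strip of width $\delta$ in direction $\theta$ now has mass $O(\delta^{\alpha/2+2\e})$, and we have discarded mass $O(\delta^{2\e}\log(1/\delta))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:boot}]
Let $\alpha_*\in(0,2]$ be the supremum of the $\alpha$ for which $\cN$ has dimension at least $\alpha$.

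\head{Step 1: $\alpha_*=2$.} Suppose $\alpha_*<2$. Let $\eta>0$ be small. Given a small $\delta$, choose $k_1$ with
\[
\lambda k_1=(\tfrac12-2\eta)\log(1/\delta)+O(1),
\]
and let $\pi$ be the law of $\theta(g_{k_1})$. By Theorem \ref{T:rmp}(2), $\pi(I)\lesssim|I|^{\kappa'}$ whenever $|I|\geq\delta$, where $\kappa'>0$ does not depend on $\eta$ or $\delta$. Let $\e$ be given by Lemma \ref{L:strips} for $\alpha_*$ and $\kappa'$. Fix a positive $\alpha\in(\alpha_*-\e/3,\alpha_*)$, with its constants $c$ and $C$, and fix $\eta\le\e/100$.

Let $\nu\in\cN$ and $k\ge k_1+C\log(1/\delta)$, and put $\nu_1=\mu^{*(k-k_1)}*\nu$. This measure is $(\alpha,\rho,c)$-spread for each dyadic $\rho\in[\delta,\delta^\eta]$. Take the minimum of the corresponding measures $\nu'$, and then remove the part where $d(y,\Sigma)\le\delta^{2\eta}$. We obtain $\nu_2\le\nu_1$, having lost a mass bounded by a positive power of $\delta$. For all balls $B$ of radius $\rho\ge\delta$,
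\[
(\nu_2)_x(B)\lesssim\delta^{-\e/3}\rho^{\alpha_*}.
\]
For $\rho\geq\delta^\eta$ this is trivial.

Lay out the triangles of our triangulation in the plane, by translations and one fixed rescaling, and apply Lemma \ref{L:strips} to each $(\nu_2)_x$. Let $g$ have law $\mu^{*k_1}$. By that lemma and Theorem \ref{T:rmp}(1), the following holds for each $x$, except with probability bounded by a positive power of $\delta$. We have
\[
\delta^{-1/2+3\eta}\le\|g\|\le\delta^{-1/2+\eta},
\]
and there is a measure $\nu_{x,g}\le(\nu_2)_x$, lacking mass at most $\delta^\e$, that gives mass $O(\delta^{\alpha_*/2+\e})$ to the intersection of any triangle with any strip of width $\delta$ in direction $\theta(g)$. For the exceptional $g$, set $\nu_{x,g}=0$.

Put $r=\delta^{1/2+3\eta}$, and let $B$ be a ball of radius $r$. Suppose $g^{-1}B$ contains a point $y$ in the support of $\nu_{x,g}$. Every point of $g^{-1}B$ is within $2r\|g\|\le2\delta^{4\eta}$ of $y$, which is much less than $d(y,\Sigma)$. So $g^{-1}B$ lies in a Euclidean disc about $y$. There it is contained in an ellipse with major axis in direction $\theta(g)$ and minor semi-axis $2r/\|g\|\le2\delta$. This ellipse meets boundedly many triangles. Therefore, for small $\delta$,
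\[
\nu_{x,g}(g^{-1}B)\le C'\delta^{\alpha_*/2+\e}\le r^{\alpha_*+\e}.
\]
Since $\Gamma$ preserves $m$, the fiber measures $\sum_g\mu^{*k_1}(g)\,g\nu_{g^{-1}x,g}$ define a measure below $\mu^{*k}*\nu$. It shows that $\mu^{*k}*\nu$ is $(\alpha_*+\e,r,c')$-spread, with $c'>0$ independent of $\delta$. The condition on $k$ holds once $k$ exceeds a fixed multiple of $\log(1/r)$. This contradicts the definition of $\alpha_*$.

\head{Step 2: equidistribution.} Assume $\int f\,dm=0$ and $\|f\|\le1$. For small $r$, let $k_2=\lfloor\log(1/r)/(2\log L)\rfloor$ and $F=P^{k_2}f$. The function $F$ has Lipschitz constant at most $r^{-1/2}$. By Proposition \ref{P:L2}, $\int|F|\,dm\lesssim r^{c_1}$ for some $c_1>0$.

By Step 1, $\cN$ has dimension at least $\alpha=2-c_1/2$. If $k$ is at least a large multiple of $\log(1/r)$, then $\nu_1=\mu^{*(k-k_2)}*\nu$ is $(\alpha,r,c)$-spread. Cover $X$ by balls of radius $r$ with bounded overlap. Comparing $|F|$ with its average on each ball gives
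\[
\left|\int f\,d(\mu^{*k}*\nu)\right|\le\int|F|\,d\nu_1\lesssim r^c+r^{1/2}+r^{\alpha-2}\int|F|\,dm\lesssim r^c+r^{1/2}+r^{c_1/2}.
\]
Take $\log(1/r)$ to be a small fixed multiple of $k$.
\end{proof}

\begin{cor}\label{C:nonatomic}
Let $\nu$ be a stationary probability measure on $X^n$ that projects to $m$ on $X^{n-1}$. If almost every $\nu_x$ is non-atomic, then $\nu=m$.
\end{cor}

\begin{proof}
Stationarity says that $\nu_x=\bE\,g_k\nu_{g_k^{-1}x}$ for every $k$. If $B$ has radius $r$, Jensen's inequality gives
\[
\nu_x(B)^2\le\bE\,(\nu_{g_k^{-1}x}\otimes\nu_{g_k^{-1}x})\{(y,y'):d(g_ky,g_ky')\le2r\}.
\]
Take the supremum over $B$, integrate in $x$, and use the invariance of $m$:
\[
\int\sup_B\nu_x(B)^2\,dm(x)\le\iiint\Prob\big(d(g_ky,g_ky')\le2r\big)\,d\nu_x(y)\,d\nu_x(y')\,dm(x).
\]
Almost surely $y\ne y'$. By Lemma \ref{L:repel} and Fatou's lemma, the upper limit of the right side as $k\to\infty$ is $O(r^s)$. So $\sup_B\nu_x(B)\le r^{s/4}$ outside a set of $x$ of measure $O(r^{s/2})$. Proposition \ref{P:boot} now applies to $\cN=\{\nu\}$.
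\end{proof}

\section{Proofs of Theorems \ref{T:per}, \ref{T:rate} and \ref{T:gap}}\label{S:one}

\subsection{Galois conjugate coordinates.}
On the countable set $Z$, the function $\sigma\circ z$ satisfies the Galois conjugate of \eqref{E:cocycle}. We show that no measurable function on $X$ does so almost everywhere.

\begin{prop}\label{P:section}
There is no measurable $b:X\to\bC^2$ such that for all $g\in\Gamma$ and $m$-almost every $y$,
\begin{equation}\label{E:section}
b(gy)=g^\sigma b(y)+\sigma(c(g,y)).
\end{equation}
\end{prop}

\begin{proof}
Suppose $b$ exists, and let $\gamma$ be as in Lemma \ref{L:conj}. For $g=\gamma$, equation \eqref{E:section} has a bounded solution: in each eigenline of $\gamma^\sigma$, sum a geometric series along the forward or backward orbit of $y$. The difference $D$ of two measurable solutions satisfies $D(\gamma y)=\gamma^\sigma D(y)$, so it vanishes almost everywhere by Poincar\'e recurrence. Hence $b$ is essentially bounded.

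Let $y$ and $y'$ be joined by a segment in $X\setminus\Sigma$ with holonomy $v$. Then $z(y')-z(y)-v\in\Lambda$, and this vector takes only finitely many values when $|v|\le1$. Put
\[
\Delta(y,y')=b(y')-b(y)-\sigma\big(z(y')-z(y)-v\big).
\]
Equations \eqref{E:cocycle} and \eqref{E:section} give $\Delta(\gamma y,\gamma y')=\gamma^\sigma\Delta(y,y')$. If $v$ is in the contracting direction of $\gamma$, then $\Delta(\gamma^ky,\gamma^ky')$ stays bounded as $k\to\infty$. So for almost every such pair, $\Delta(y,y')$ lies in the contracting line of $\gamma^\sigma$.

On the universal cover of $X\setminus\Sigma$, choose a developing map $\tilde z$ with $\tilde z-z\in\Lambda$, and let
\[
\tilde b=b+\sigma(\tilde z-z).
\]
This function is locally bounded, and its increment along a segment is $\Delta$.

Neither $\Gamma$ nor $\Gamma^\sigma$ has a finite orbit on the projective line, and no group is a finite union of cosets of subgroups of infinite index. So there are conjugates $\gamma_1,\gamma_2,\gamma_3$ of $\gamma$ with distinct contracting directions, such that the $\gamma_j^\sigma$ also have distinct contracting lines. Let $\partial_j$ be the derivative in the contracting direction of $\gamma_j$. Let $\ell_j$ be a non-zero linear form vanishing on the contracting line of $\gamma_j^\sigma$, and put $f_j=\ell_j\circ\tilde b$. We have shown that $\partial_jf_j=0$ in the sense of distributions. Also
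\[
f_3=a_1f_1+a_2f_2\qquad\text{with }a_1,a_2\ne0 .
\]
Applying $\partial_2\partial_3$ gives $\partial_2\partial_3f_1=0$. Together with $\partial_1f_1=0$, this shows that $f_1$ is affine. The same is true of $f_2$. Thus $\tilde b=M\tilde z+\text{const}$ for a real linear map $M:\bR^2\to\bC^2$.

A deck transformation with period $w$ adds $w$ to $\tilde z$ and $\sigma(w)$ to $\tilde b$. Hence $Mw=\sigma(w)$ for all absolute periods, and so for all $w\in K^2$. For $t\in K$ and $w\neq0$ we get $t\,\sigma(w)=M(tw)=\sigma(t)\sigma(w)$. So $\sigma$ is the inclusion, a contradiction.
\end{proof}

\begin{prop}\label{P:gap}
The set $\Per(\Gamma)$ is finite, and $P$ has norm less than $1$ on $\ell^2(Z\setminus\Per(\Gamma))$.
\end{prop}

\begin{proof}
It is enough to find a finite invariant set $F$ such that $P$ has norm less than $1$ on $\ell^2(Z\setminus F)$. Indeed, a finite orbit in $Z\setminus F$ would give an invariant vector, so $F=\Per(\Gamma)$.

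Suppose there is no such set. Write the countable set $\Per(\Gamma)$ as an increasing union of finite invariant sets $F_j$. There are almost invariant unit vectors $\xi_j\in\ell^2(Z\setminus F_j)$. The probability measures $|\xi_j|^2$ are almost invariant in total variation. Push them forward to the compact space $X\times\bP(\bC^2\oplus\bC)$ by
\[
y\mapsto\big(y,[\sigma(z(y)):1]\big),
\]
and let $\rho$ be a weak limit.

The projection of $\rho$ to $X$ is invariant. An atom of it would lie on a finite orbit. That orbit is contained in $F_j$ for large $j$, so Lemma \ref{L:blowup} rules this out. By Corollary \ref{C:nonatomic}, the projection is $m$.

By \eqref{E:cocycle}, the map above is equivariant for the action
\[
g\,(y,[b:t])=\big(gy,[\,g^\sigma b+t\,\sigma(c(g,y)):t\,]\big).
\]
Each $g$ acts continuously outside a closed set that lies over finitely many segments, and this set is $\rho$-null. So $\rho$ is invariant. By Lemma \ref{L:conj}, it gives no mass to the invariant set $t=0$. Hence $\rho$ is an invariant measure on $X\times\bC^2$.

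Choose $y$ according to $m$, and choose two independent points of $\bC^2$ according to $\rho_y$. The law of their difference is $\Gamma^\sigma$-invariant. By Lemma \ref{L:conj} again, it is concentrated at $0$. So $\rho_y$ is a point mass at some $b(y)$, and $b$ contradicts Proposition \ref{P:section}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gap}]
Only the orbits outside $Z$ remain. The stabilizer of a point outside $Z$ has no hyperbolic element, so it is amenable. The norm of $P$ on such an orbit is therefore at most its norm on $\ell^2(\Gamma)$. That norm is less than $1$ because $\Gamma$ is not amenable.
\end{proof}

\subsection{A closing lemma.}

\begin{lem}\label{L:liouville}
Fix an integer $q\geq1$. There is $C$ with the following property. Consider a system of linear equations in two unknowns whose coefficients and constant terms lie in $q^{-1}\mathcal O_K$ and have all their conjugates bounded by $H\ge2$. Suppose $u\in\bR^2$ satisfies each equation up to an error $\e\le H^{-C}$. Then there is an exact solution in $K^2$ within $H^C\e$ of $u$.
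\end{lem}

\begin{proof}
We may assume $\e>0$. By taking norms, every non-zero minor of the augmented matrix has absolute value at least $H^{-O(1)}$. Let $j\le2$ be the rank of the coefficient matrix. Column operations replace the constant terms by the errors at $u$. So every minor of size $j+1$ of the augmented matrix is at most $H^{O(1)}\e$, and hence is zero. The system is therefore equivalent to $j$ equations with a non-zero minor of size $j$. Give the free variables rational values very close to those of $u$, and solve for the others.
\end{proof}

\begin{lem}\label{L:initial}
There are $\alpha,c_0>0$ such that the following holds for small $r$. If $d(y,\Per(\Gamma))\ge r^{1/4}$ and $k=\lfloor c_0\log(1/r)\rfloor$, then $\Prob(g_ky\in B)\le r^\alpha$ for every ball $B$ of radius $r$.
\end{lem}

\begin{proof}
Let $W$ be the set of $g\in\supp\mu^{*k}$ with $gy\in B$. We may assume it contains an element $g'$. Each $h=g'^{-1}g$ with $g\in W$ moves $y$ by at most $2rL^k$.

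The ball $D$ of radius $r^{1/4}/2$ about $y$ is a Euclidean disc. Let $z_D$ be the translation chart on $D$ with $z_D(y)=z(y)$. If $c_0$ is small, then $hy\in D$, and
\[
z_D(hy)=hz(y)+c_h\qquad\text{with }c_h\in\Lambda .
\]
Here $c_h$ differs from $c(h,y)$ by an element of a fixed finite set. The entries of $h$ and $c_h$ lie in $q^{-1}\mathcal O_K$ for a fixed $q$, because $\Lambda$ is finitely generated and invariant. Their conjugates are at most $e^{O(k)}$, by induction on word length using the identity $c(gg'',y)=g\,c(g'',y)+c(g,g''y)$.

The vector $z(y)$ solves all the equations $(h-I)u+c_h=0$ up to an error $2rL^k$. If $c_0$ is small, Lemma \ref{L:liouville} gives an exact solution $u_*\in K^2$ within $r^{1/2}L^{-2k}$ of $z(y)$. Let $y_*\in D$ be the point with $z_D(y_*)=u_*$. Each $h$ maps the segment from $y$ to $y_*$ into $D$, so $z_D(hy_*)=hu_*+c_h=u_*$. That is, $gy_*=g'y_*$ for all $g\in W$.

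The point $y_*$ is in $Z$, and it is too close to $y$ to be periodic. By Proposition \ref{P:gap},
\[
\mu^{*k}(W)\le\Prob(g_ky_*=g'y_*)\le\|P\|^k_{\ell^2(Z\setminus\Per(\Gamma))},
\]
and this is at most a positive power of $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rate}]
For $y\notin\Per(\Gamma)$, let $k(y)=\lceil C_0\max(0,-\log d(y,\Per(\Gamma)))\rceil$. Let $\cN$ consist of the measures $\mu^{*k}*\delta_y$ with $k\ge k(y)$. If $C_0$ is large, Lemma \ref{L:repel} shows that $\int d(\cdot,\Per(\Gamma))^{-s}d\nu$ is bounded on $\cN$. So each $\nu\in\cN$ gives mass $O(r^{s/4})$ to the $r^{1/4}$-neighborhood of $\Per(\Gamma)$. Since $\mu*\cN\subset\cN$, Lemma \ref{L:initial} implies that $\cN$ has positive dimension.

By Proposition \ref{P:boot}, the error at time $k$ is $O(e^{-c(k-k(y))}\|f\|)$. This bound is trivial if $k<k(y)$. Decreasing $c$ so that $cC_0\le1$ gives the theorem.
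\end{proof}

\begin{proof}[Proof of Theorem \ref{T:per}]
If $\Gamma$ is finitely generated, choose an admissible $\mu$ generating it and apply Proposition \ref{P:gap} and Theorem \ref{T:rate}. In general, the finite sets $\Per(\Gamma_0)$ decrease as $\Gamma_0$ increases through the finitely generated non-elementary subgroups of $\Gamma$. So they are eventually constant. The eventual value is invariant under $\Gamma$, and hence equals $\Per(\Gamma)$. Apply the finitely generated case to a subgroup $\Gamma_0$ with $\Per(\Gamma_0)=\Per(\Gamma)$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:many}

We first show, by induction on $n$, that an ergodic stationary probability measure $\nu$ with $\nu(E_n)=0$ is equal to $m$. By induction, $\nu$ projects to $m$ on $X^{n-1}$.

Let $\phi(x,y)=\nu_x(\{y\})$. Stationarity gives $\phi=\sum_g\mu(g)\,\phi\circ g^{-1}$. The functions $\phi\circ g^{-1}$ all have the same finite norm in $L^2$ of the product of $m$ and counting measure. By strict convexity they are all equal to $\phi$. If $\phi=0$, then $\nu=m$ by Corollary \ref{C:nonatomic}. Otherwise, by ergodicity, $\nu$ is invariant and $\nu_x$ is uniform on a set $S(x)$ of constant finite cardinality $N$, with
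\[
S(gx)=gS(x).
\]
For $n=1$ this says that $\nu$ is supported on $\Per(\Gamma)=E_1$, which is excluded. So we assume $n\ge2$ and seek a contradiction. By the case $n=1$, the last coordinate is distributed according to $m$.

Fix $i<n$. For $v\in\bR^2$, let $x+v$ be the result of moving $x_i$ along a segment with holonomy $v$. This operation is defined almost everywhere and preserves $m$, and $g(x+v)=gx+gv$. Since $S$ is measurable, $S(\,\cdot+v)$ depends continuously on $v$ in the topology of convergence in measure.

\subsection{Parallel motion.}

\begin{lem}\label{L:parallel}
Given $\eta>0$, let $\e_1$ be sufficiently small, and then let $\e$ be sufficiently small. There is a vector $v$ with $\e\le|v|\le L\e$ such that the following holds for $(x,t)\in X^{n-1}\times[0,1]$ outside a set of measure $\eta$. Each point of $S(x)$ is joined to a point of $S(x+tv)$ by a segment parallel to $v$ of length at most $\e_1$.
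\end{lem}

\begin{proof}
Let $r_0$ satisfy $(*)$ for $\supp\mu$. Let $v_0$ be a vector with $0<|v_0|<\e$, and let $\tau$ be the first time $k$ at which $|g_kv_0|\ge\e$.

\begin{sublem}\label{SL:return}
Fix $y,y'\in X$. The probability that $d(g_\tau y,g_\tau y')\le\e_1$, but $d(g_ky,g_ky')\ge r_0$ for some $k\leq\tau$, tends to $0$ with $\e_1$. The convergence is uniform in $y$, $y'$, $\e$ and $v_0$.
\end{sublem}

\begin{proof}
Let $k$ be the last time before $\tau$ at which the distance is at least $r_0$, and put $j=\tau-k$. Then $j\ge j_0$, where $j_0=\log(r_0/\e_1)/\log L$. Also $|g_kv_0|\ge\e L^{-j}$.

At time $k+1$ the shortest path between the two points contains a segment of length at least $r_0/(2L)$. By $(*)$, the image of this segment $j-1$ steps later has length less than $r_0$. For fixed $k$ and $j$, and conditionally on the first $k+1$ steps, this has probability $O(e^{-cj})$ by Theorem \ref{T:rmp}(1).

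For fixed $j$, the expected number of times $k<\tau$ with $|g_kv_0|\ge\e L^{-j}$ is $O(j)$. Indeed, after any such time, Theorem \ref{T:rmp}(1) shows that $\tau$ occurs within $O(j)$ steps with conditional probability at least $1/2$. The probability in question is therefore $O(\sum_{j\ge j_0}je^{-cj})$.
\end{proof}

Choose $\e_1$ so that the probability in the sublemma is at most $\eta/(3N^2)$, and so that $d(S(x),\Sigma)>2\e_1$ with probability at least $1-\eta/3$. Then choose $\e$ so that, for every $|w|\le L\e$, each point of $S(x)$ is within $\e_1$ of $S(x+w)$ with probability at least $1-\eta/3$.

Choose $x$ and $t$ at random, independently of the walk. The point $g_\tau x$ has law $m$ and is independent of $(g_\tau,t)$. Apply the two preceding statements to $g_\tau x$ and $w=tg_\tau v_0$, and apply the sublemma to the $N^2$ pairs in $S(x)\times S(x+tv_0)$. With probability at least $1-\eta$, each point of $S(g_\tau x)$ is joined to a point of $S(g_\tau x+tg_\tau v_0)$ by a straight segment of length at most $\e_1$, and the endpoints of this segment were within $r_0$ of each other at all earlier times.

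By $(*)$, the holonomy of such a segment is $g_\tau u$ with $|u|\le r_0$. Hence
\[
|g_\tau u\wedge g_\tau v_0|=|u\wedge v_0|\le r_0|v_0|.
\]
Fix an outcome of the walk for which this event has conditional probability at least $1-\eta$. We obtain a vector $v=g_\tau v_0$ that satisfies the lemma, except that the segments only have wedge product at most $r_0|v_0|$ with $v$. Let $v_0\to0$ along a sequence for which $v$ converges. Since $S(\,\cdot+tv)$ is continuous in measure as a function of $v$, the limit vector satisfies the lemma.
\end{proof}

\subsection{Linear motion.}
Freezing the coordinates $x_j$ with $j\ne i$ disintegrates $\nu$ into measures on $X\times X$, with coordinates $(x_i,y)$. We call these \emph{slices}. A \emph{plane of slope $a\in\bR$} is a subset of a product of two Euclidean discs given by an equation $y=ax_i+b$ in translation charts.

\begin{lem}\label{L:plane}
There is $a\in\bR$ such that almost every slice is carried by countably many planes of slope $a$.
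\end{lem}

\begin{proof}
The set of points lying on a plane of positive mass in their slice is $\Gamma$-invariant. Only countably many planes through a given pair of discs have positive mass, and two of them meet in at most one point. So the slope is well defined almost everywhere on this set, and it is $\Gamma$-invariant. By ergodicity, it suffices to show that the set has positive measure.

Since $\Gamma$ has no finite orbit on the compact space $\bP^1(\bR)$, there is a finite set $\Phi\subset\Gamma$ such that every line has three images under $\Phi$ whose mutual angles are bounded below by a fixed constant. Let $v$ be given by Lemma \ref{L:parallel}. By equivariance of $S$, its conclusion also holds for three such images $e_1,e_2,e_3$ of $v$, with $O(\e_1)$ in place of $\e_1$.

We may take $\e_1$ so small that, with probability $1-\eta$, the points of $S(x)$ are separated from each other and from $\Sigma$ by much more than $\e_1$. Let $\Pi$ be a parallelogram in $X$ whose sides are parallel to $e_1$ and $e_2$, whose diagonal is parallel to $e_3$, and whose diameter is a small fixed multiple of $\e$. Average over the position of $\Pi$ and over the frozen coordinates. For most choices we obtain the following, where ``most'' means all but a proportion tending to $0$ with $\eta$.
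\begin{itemize}
\item For most $x_i\in\Pi$, exactly one point $\psi(x_i)$ of $S(x)$ lies in a certain fixed Euclidean disc of radius $O(\e_1)$.
\item For each $j$, and most pairs of points of $\Pi$ on a common line in direction $e_j$, the two values of $\psi$ differ by a multiple of $e_j$.
\end{itemize}

Use linear coordinates $(s,t)$ in which $\Pi=[-1,1]^2$ and $e_1,e_2,e_3$ are parallel to $(1,0)$, $(0,1)$, $(1,-1)$. Use the same basis for the values of $\psi$. The second property gives measurable functions $f_1,f_2,f_3$ such that, on most of $\Pi$,
\[
\psi(s,t)=(f_1(s),f_2(t))\qquad\text{and}\qquad f_1(s)+f_2(t)=f_3(s+t).
\]
Fix any $u$ with $|u|\le1/4$. For most $(s,t)\in[-\frac12,\frac12]^2$, the second equation holds at both $(s+u,t)$ and $(s,t+u)$. Then
\[
f_1(s+u)-f_1(s)=f_2(t+u)-f_2(t).
\]
So there is a number $A(u)$ that equals the left side for most $s$ and the right side for most $t$. If $\eta$ is small, it follows that $A(u+u')=A(u)+A(u')$ for $|u|,|u'|\le1/8$. As $A$ is measurable, $A(u)=au$ on this interval, for some $a\in\bR$. By Fubini's theorem, $f_1(s)-as$ and $f_2(t)-at$ are each constant on most of $[0,1/8]$. So $\psi(x_i)=ax_i+b$ on a subset of $\Pi$ of positive measure.
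\end{proof}

\subsection{Conclusion.}
Let $a=a_i$ be the slope given by Lemma \ref{L:plane}, and define $T_v(x,y)=(x+v,y+av)$. This map is defined $\nu$-almost everywhere. Let $\omega_i(v)$ be the total variation distance between $T_v\nu$ and $\nu$.

On each plane, a slice has an integrable density. By continuity of translation in $L^1$ and dominated convergence, $\omega_i(v)\to0$ as $v\to0$. On the other hand $gT_v=T_{gv}g$, so $\omega_i(gv)=\omega_i(v)$ for all $g\in\Gamma$. Hence $\omega_i(v)=0$ whenever $v$ is in the contracting direction of a hyperbolic element. This is Mautner's argument. Using two such directions, we see that almost every slice has locally constant density along each plane in $(X\setminus\Sigma)^2$.

If $a_i=0$, then $S(x)$ does not depend on $x_i$. If this happens for every $i<n$, then $S$ is a fixed finite invariant set. So it lies in $\Per(\Gamma)$, contradicting $\nu(E_n)=0$.

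Suppose instead that $a=a_i\ne0$. A typical slice gives the same density to all its planes, because $\nu_x$ is uniform on $N$ points. It has finite mass, so its support in $(X\setminus\Sigma)^2$ is locally a finite union of planes. The support is thus a closed complex curve of finite area. By Bishop's extension theorem \cite{Bi}, an analytic curve of finite area in the complement of an analytic subset has analytic closure. So the closure of the support is a compact curve in $X\times X$.

Let $Y$ be the normalization of one of its components, with projections $p_1,p_2:Y\to X$. Then $p_2^*\omega=a\,p_1^*\omega$. The surface $(Y,p_1^*\omega)$ does not cover a torus, since its periods span $K^2$ over $\bQ$. By M\"oller's theorem it has a unique minimal translation quotient. Composing either $p_1$ or $p_2$ with $X\to\Xmin$ gives this quotient, up to rescaling the one-form. So the two compositions differ by an automorphism of $\Xmin$ that multiplies the one-form by $a$. This automorphism has finite order, so $a=\pm1$, and it is the identity or $J$. Therefore $\pi_Q(x_i)=\pi_Q(y)$ almost everywhere, again contradicting $\nu(E_n)=0$.

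This completes the induction. By ergodic decomposition, $m$ is the only stationary probability measure on $X^n\setminus E_n$.

Now let $p=(y_1,\dots,y_n)\notin E_n$. By uniqueness of the minimal quotient, $\Gamma$ acts on $\Xmin$, commuting with $J$. Apply Lemma \ref{L:repel} on $X$ to each $y_i$ and the finite set $\Per(\Gamma)$. Apply it on $\Xmin$ to the pairs $(\bar y_i,\bar y_j)$ and $(\bar y_i,J\bar y_j)$ for $i\ne j$, where the bar denotes the image in $\Xmin$. It follows that no weak limit of the averages $\frac1N\sum_{k\le N}\mu^{*k}*\delta_p$ gives mass to $E_n$. These limits are stationary, so they are all equal to $m$. In particular the orbit of $p$ is dense.

Finally, if $\Gamma$ is not finitely generated, apply this to a finitely generated non-elementary subgroup with the same periodic points. Such a subgroup was found in the proof of Theorem \ref{T:per}. \qed

\end{document}
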